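\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fX}{\mathfrak X}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\inv}{^{-1}}

\begin{document}

\title{Invariant vector fields and structural stability}
\author{Claude}
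\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the $C^1$ stability conjecture for vector fields invariant under an arbitrary action of a compact Lie group on a closed manifold. Such a field satisfies Axiom~A and strong transversality relative to the group orbits if and only if it is structurally stable among invariant fields and the symmetry forces no non-transverse connection at a relative equilibrium. The last proviso cannot be dropped. It becomes unnecessary if equivalences are required to preserve time near relative equilibria, and it is not needed for diffeomorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the oldest questions in dynamics asks which systems keep their phase portrait under perturbation. In the absence of symmetry, Palis and Smale \cite{PS} conjectured that they are the systems satisfying Axiom~A and strong transversality. Sufficiency is due to Robbin \cite{Rb} and Robinson \cite{Ro}. Necessity in the $C^1$ topology, known as the stability conjecture, was proved by Ma\~n\'e \cite{M3} for diffeomorphisms and by Hayashi \cite{Ha} for flows.

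Here we take up the same question for systems with symmetry. Field \cite{F1,F2,F3} laid the foundations and proved sufficiency theorems. Necessity does not follow from the classical case, even for a group of order two. There are fewer perturbations, so stability is a weaker hypothesis. Moreover, the classical proofs exclude non-transverse connections and cycles by perturbing them away, whereas with symmetry they can survive every perturbation \cite{F1,GH}.

Let $G$ be a compact Lie group acting smoothly on a closed manifold $M$ with an invariant metric. Write $\fX$ for the space of invariant $C^1$ vector fields with the $C^1$ topology, and $\Phi_t$ for the flow of $X\in\fX$. An equivariant map $\psi:M\to\fg$ defines an invariant vector field $\psi_M(x)=\psi(x)\cdot x$. In the language of Hepworth \cite{Hep} and Lerman \cite{L}, the fields $X$ and $X+\psi_M$ are {\sf isomorphic}. Their flows differ by a drift along the group orbits. The drift can be changed at will, so a notion of stability has to disregard it.

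\begin{definition}
An {\sf equivalence} from $X$ to $Y$ is an equivariant homeomorphism of $M$ that takes the oriented trajectories of $X$ in $M/G$ onto those of $Y$. It is {\sf strict} if it also preserves their time parametrization in some neighborhood of the relative equilibria. The field $X$ is {\sf (strictly) structurally stable} if it is (strictly) equivalent to every nearby $Y\in\fX$.
\end{definition}

The flow and the action combine to an action of $G\times\R$, and ``invariant set'' refers to this action. Put
\[
\ft_x=\fg\cdot x+\R X(x),\qquad d(x)=\dim\ft_x,\qquad \nu_x=T_xM/\ft_x .
\]
A {\sf critical element} is a compact orbit of $G\times\R$, that is, a relative equilibrium or a relative periodic orbit.

\begin{definition}
A compact invariant set is {\sf hyperbolic} if $d$ is locally constant on it and the vector bundle $\nu$ over it is a sum $\nu^s\oplus\nu^u$ of a uniformly contracted and a uniformly expanded invariant subbundle. The rank $u$ of $\nu^u$ is the {\sf index}. The field $X$ satisfies {\sf Axiom A} if its nonwandering set is hyperbolic and is the closure of the union of the critical elements.

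Let $E^s_x$ (respectively $E^u_x$) consist of the $v\in T_xM$ for which the image of $T\Phi_t(v)$ in $\nu$ tends to zero as $t\to+\infty$ (respectively $t\to-\infty$). {\sf Strong transversality} means that $E^s_x+E^u_x=T_xM$ for all $x$.
\end{definition}

For finite $G$ these two conditions together are the classical ones. There is also a dual condition. The space $\nu_x^*$ consists of the covectors of zero momentum that annihilate $X(x)$. Let $D^+_x$ and $D^-_x$ be the subspaces of $\nu^*_x$ formed by the covectors whose forward, respectively backward, trajectory under the cotangent lift of the flow is bounded. We call a subset of $M$ {\sf regular} if $D_x^+\cap D_x^-=0$ at each of its points.

Finally, let $\gamma,\gamma'$ be hyperbolic critical elements. A {\sf connection} from $\gamma$ to $\gamma'$ is the $G\times\R$ orbit of a point $x\in W^u(\gamma)\cap W^s(\gamma')$. The stabilizer $H=G_x$ acts on $V=\nu_x$ and preserves the images $V^u,V^s$ of the tangent spaces of the two manifolds. The connection is {\sf transverse} if $V=V^u+V^s$. It is {\sf forced} if $V^H\subset V^u+V^s$ but some irreducible representation of $H$ occurs more often in $V$ than in $V^u\oplus V^s$. A forced connection persists under invariant perturbations and cannot be made transverse.

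\begin{theorem}\label{thm:main}
For $X\in\fX$ the following are equivalent.
\begin{enumerate}
\item $X$ satisfies Axiom A and strong transversality.
\item $M$ is regular.
\item $X$ is strictly structurally stable.
\item $X$ is structurally stable, and no forced connection of $X$ begins or ends at a relative equilibrium.
\end{enumerate}
\end{theorem}

The substance of the theorem is that (3) and (4) each imply (1). For the trivial group this is Hayashi's theorem. Two special cases deserve their own statements.

\begin{corollary}\label{cor:flow}
An invariant vector field without relative equilibria is structurally stable if and only if it satisfies Axiom A and strong transversality. If $G$ is finite, this happens if and only if it is structurally stable among all $C^1$ vector fields.
\end{corollary}

Call an equivariant diffeomorphism $f$ {\sf stable} if for every $C^1$-close equivariant $f'$ there are an equivariant homeomorphism $h$ and a continuous equivariant $\psi:M\to\fg$ with $hfh\inv(y)=\exp(\psi(y))\cdot f'(y)$ for all $y$.

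\begin{corollary}\label{cor:diff}
A smooth equivariant diffeomorphism is stable if and only if its suspension satisfies Axiom A and strong transversality.
\end{corollary}

In the direction of sufficiency we get more than an equivalence. Every nearby field is conjugate to $X$ after a time change and a continuous isomorphism.

\begin{theorem}\label{thm:stab}
Suppose $M$ is regular for $X$. For every $Y\in\fX$ close to $X$ there are an equivariant homeomorphism $h$, a continuous $G$-invariant function $f$ vanishing near the relative equilibria of $Y$, and a continuous equivariant map $\psi:M\to\fg$, such that $h$ takes the integral curves of $X$ to integral curves of
\[
(1+f)Y+\psi_M .
\]
As $Y\to X$ we have $h\to\mathrm{id}$, $f\to0$ and $\psi\to0$ uniformly.
\end{theorem}

\begin{example}
The proviso in (4) is needed. Let $\Z/2$ act on $(\R/2\pi\Z)^2$ by $y\mapsto-y$, and let
\[
X=\sin x\,\partial_x-\cos x\sin y\,\partial_y .
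\]
There are a source and a sink on the circle $y=\pi$, and two saddles joined by two forced connections on the circle $y=0$. Every nearby invariant field has the same configuration of separatrices. The usual cell by cell construction on the annulus $0\le y\le\pi$ gives an equivalence (compare \cite{dR}). So $X$ is structurally stable, although strong transversality fails.
\end{example}

Here is the plan. Section~\ref{sec:reg} proves a shadowing lemma near regular sets and Theorem~\ref{thm:stab}. Section~\ref{sec:pert} collects the perturbation lemmas that we use. In Section~\ref{sec:conn} we rule out non-transverse connections by means of a numerical invariant of equivalence. Section~\ref{sec:ind} completes the proof by induction on orbit types. Section~\ref{sec:rel} discusses earlier work and the origin of the methods.

\section{Regular sets, shadowing and stability}\label{sec:reg}

In this section we show that condition (2) of Theorem~\ref{thm:main} implies the other three. We work near an arbitrary regular set, since the induction will need this.

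Recall from \cite{F1,HPS} that a hyperbolic critical element $\gamma$ is an isolated invariant set, that it persists under perturbation, and that compact parts of its stable and unstable manifolds vary continuously in the $C^1$ topology. A critical element is hyperbolic exactly when it is regular. For $x\in W^s(\gamma)$ the space $D^+_x$ is the annihilator of $T_xW^s(\gamma)$ and has dimension $u(\gamma)$. The same holds for $D^-$ and $W^u$ with time reversed. Hence a connection is transverse exactly when it is regular.

Embed $M$ equivariantly in an orthogonal representation $\R^n$ of $G$, and identify a tubular neighborhood with a disc bundle in the normal bundle. Extend each $Y\in\fX$ to it as the horizontal lift of $Y$ minus the radial field. The extension is invariant and $C^1$. Its flow commutes with the projection to $M$ and multiplies the distance to $M$ by $e^{-t}$.

Fix a smooth $G$-invariant function $\beta$, with values in $[0,1]$, whose zero set in $M$ contains no complete trajectory of $X$ other than relative equilibria. Put
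\[
A(x)=DX(x),\qquad J(x):\fg\oplus\R\to\R^n,\quad J(x)(\psi,s)=\psi\cdot x+s\beta(x)X(x).
\]
Adjoints are taken with respect to invariant inner products. Along a curve $c$ in $M$ consider the linear system on $\R^n\oplus\R^n$
\begin{equation}\label{eq:lin}
\dot v=A(c)v-J(c)J(c)^*\alpha,\qquad \dot\alpha=-v-A(c)^*\alpha .
\end{equation}

\begin{lemma}\label{lem:dich}
Over the flow on a regular compact invariant set $B$, the system \eqref{eq:lin} is uniformly hyperbolic.
\end{lemma}

\begin{proof}
Solutions satisfy
\begin{equation}\label{eq:Q}
\tfrac{d}{dt}\langle v,\alpha\rangle=-|v|^2-|J^*\alpha|^2 .
\end{equation}
If a solution is bounded on a half line, then $v$ is square integrable and uniformly continuous there. So $v$ and $\langle v,\alpha\rangle$ tend to zero at the infinite end.

A solution bounded on $\R$ therefore has $v\equiv0$ and $J^*\alpha\equiv0$, and $\alpha$ is a trajectory of the cotangent lift. It annihilates $\fg\cdot x$. It also annihilates $X$: the pairing $\langle\alpha,X\rangle$ is constant, and either $\beta\ne0$ somewhere on the trajectory or $X\in\fg\cdot x$. By regularity $\alpha$ vanishes on $TM$. Its normal component grows like $e^t$, so it vanishes too. Thus there is no nonzero bounded solution.

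Next fix $x\in B$ and consider the solutions $w=(v,\alpha)$ over the trajectory of $x$ with $\alpha(T)=0$. We claim that $\sup_{[0,T]}|w|\le C|w(0)|$ with $C$ independent of $T>0$. Otherwise, normalize a sequence of counterexamples at the time of the maximum, shift that time to $0$, and pass to a limit. We get a nonzero bounded solution either on $\R$, or on a half line $(-\infty,T_*]$ with $\alpha(T_*)=0$. The first case was excluded. In the second, \eqref{eq:Q} gives $v\equiv0$, and then $\alpha(T_*)=0$ gives $\alpha\equiv0$. This proves the claim.

Letting $T\to\infty$ we obtain an $n$-dimensional space of forward bounded solutions. Similarly there is an $n$-dimensional space of backward bounded ones. They meet in $0$, so they are complementary. For a linear flow over a compact base with no nonzero bounded solution, solutions bounded on a half line decay there at a uniform exponential rate \cite{SS}. The lemma follows.
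\end{proof}

Hyperbolicity is an open condition, by the cone criterion. So there are a $G$-invariant neighborhood $\cV$ of $B$ and $\delta,\lambda,C>0$ with the following property. Along any $C^1$ curve $c$ in $\cV$, defined on any interval, with $|\dot c-X(c)|\le\delta$, the system \eqref{eq:lin} has an exponential dichotomy, with Green function bounded by $Ce^{-2\lambda|t-\tau|}$.

Given such a curve, a field $Y\in\fX$ and an equivariant matrix function $A_0$, consider the nonlinear system
\begin{equation}\label{eq:nonlin}
\dot z=(1+s\beta(c))Y(z)+\psi\cdot z,\qquad
\dot\alpha=-(z-c)-A_0(c)^*\alpha,\qquad (\psi,s):=-J(c)^*\alpha .
\end{equation}
In the unknown $w=(z-c,\alpha)$ this is \eqref{eq:lin} plus a remainder. At $w=0$ the remainder equals $(Y(c)-\dot c,0)$. Its Lipschitz constant on $|w|\le r$ is small when $r$, $\|Y-X\|_{C^1}$ and $\|A_0-A\|_{C^0}$ are small. So the contraction principle gives a solution with $|w|\le r$ when $Y(c)-\dot c$ is small enough. It is the only such solution if the interval is $\R$. Note that if $\dot g=\psi g$, then $g\inv z$ is a reparametrized trajectory of $Y$; this is the gauge transformation of \cite{L}.

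\begin{lemma}[Shadowing]\label{lem:shad}
Let $B$ be a regular compact invariant set. There are a $G$-invariant neighborhood $\cV$ of $B$ and $\delta,\lambda,L>0$ such that the following hold.
\begin{enumerate}
\item[(a)] Let $c$ be a $C^1$ curve in $\cV$ with $e:=|\dot c-X(c)|\le\delta$. Then there is a curve $z$ in $M$, on the same interval, with $\dot z=(1+s)X(z)+\psi\cdot z$, $|s|\le\frac12$ and
\[
|z(t)-c(t)|+|s(t)|+|\psi(t)|\le L\sup_\tau e^{-\lambda|t-\tau|}e(\tau).
\]
If $c$ is periodic, so is $z$. If $c$ lies in the fixed set $M^K$ of a closed subgroup $K$, then $z$ can be taken in $M^K$.
\item[(b)] If the forward trajectory of $x$ stays in $\cV$, then $|\alpha(t)|\le Le^{-\lambda t}|\alpha|$ for $\alpha\in D^+_x$ and $t\ge0$. The same holds for $D^-$ with time reversed. In particular, invariant subsets of $\cV$ are regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve \eqref{eq:nonlin} with $Y=X$, $A_0=A$, $\beta=1$, and project $z$ to $M$. The Green operator is bounded in the supremum norm weighted by $\sup_\tau e^{-\lambda|t-\tau|}e(\tau)$, which gives the estimate. Periodicity follows from uniqueness. For the last assertion of (a), average the Green function over $K$. For (b), extend $\alpha$ by zero on the normal bundle. Then $(0,\alpha(t))$ is a forward bounded solution of \eqref{eq:lin}.
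\end{proof}

We mostly use (a) to {\sf splice}. Suppose an arc of trajectory ends close to where another begins, and both lie near $B$. Interpolate between them over one unit of time and apply (a). The resulting curve lies in one $G\times\R$ orbit, and it approaches both arcs exponentially fast away from the junction. Here and below, ``near $B$'' and ``close'' mean close enough that all the curves involved stay in $\cV$ and have error at most $\delta$.

Two hyperbolic critical elements, possibly equal, are {\sf related} if there are transverse connections between them in both directions.

\begin{lemma}\label{lem:count}
Related critical elements have the same index and the same dimension. The connections that relate them also have this dimension.
\end{lemma}

\begin{proof}
The function $d$ is invariant and lower semicontinuous. At a point $x$ of a transverse connection from $\gamma$ to $\gamma'$ we therefore have
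\[
d(\gamma)+u(\gamma)-u(\gamma')=\dim\big(T_xW^u(\gamma)\cap T_xW^s(\gamma')\big)\ge d(x)\ge\max\{d(\gamma),d(\gamma')\}.
\]
So $u(\gamma)\ge u(\gamma')$. By symmetry the indices agree, and then equality holds throughout.
\end{proof}

\begin{lemma}\label{lem:rec}
Let $B$ be a regular compact invariant set and $R$ the chain recurrent set of the flow on $B$. Then $R$ is hyperbolic. Every $x\in R$ is a limit of points $p_k$ of critical elements that lie arbitrarily near $B$. If $x$ is recurrent, one can take $G_{p_k}=G_x$. Every critical element near $B$ that passes close enough to $x$ has dimension $d(x)$ and index $u(x)$.
\end{lemma}

\begin{proof}
Shadowing closed chains through $x$ gives the points $p_k$. If $x$ is recurrent, the chains can be taken in $M^{G_x}$. Then $G_{p_k}\supset G_x$, with equality for large $k$ by the slice theorem. In this case $d(p_k)=d(x)$ for large $k$ (take $p_k=x$ if $x$ is a relative equilibrium).

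By splicing and Lemma~\ref{lem:shad}(b), any two critical elements near $B$ that pass close to $x\in R$ are related. They have a common dimension $d_*(x)$ and index $u_*(x)$, and these functions are locally constant on $R$. Choose a recurrent point $z$ in the closure of the trajectory of $x$. Then
\[
d_*(x)=d_*(z)=d(z)\le d(x)\le d_*(x),
\]
so $d=d_*$ on $R$. By Lemma~\ref{lem:shad}(b), limits of the spaces $D^\pm_{p_k}$ lie in $D^\pm_x$. Their dimensions add up to $\dim\nu_x^*$, and $D_x^+\cap D_x^-=0$. Hence $\nu^*_x=D^+_x\oplus D^-_x$ and $\dim D^+_x=u_*(x)$. The same estimate shows that this splitting is continuous and hyperbolic.
\end{proof}

\begin{corollary}\label{cor:12}
Conditions (1) and (2) of Theorem~\ref{thm:main} are equivalent.
\end{corollary}

\begin{proof}
The space $D^+_x$ annihilates $E^s_x$, and $D^-_x$ annihilates $E^u_x$. So (1) implies (2). If $M$ is regular, Lemma~\ref{lem:rec} gives Axiom A. For $v\in T_xM$ write $(v,0)=(v^s,\alpha^s)+(v^u,\alpha^u)$ according to Lemma~\ref{lem:dich}. The image of $J$ lies in the invariant family $\ft$, so the solution $v^s(t)$ is congruent to $T\Phi_t(v^s)$ modulo $\ft$. Thus the component of $v^s$ tangent to $M$ lies in $E^s_x$. Likewise that of $v^u$ lies in $E^u_x$.
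\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
The relative equilibria are hyperbolic, so we may choose $\beta$ to vanish near them. Choose $A_0$ {\em smooth} and close to $A$. For $x\in M$ let $(z,\alpha)$ be the unique solution of \eqref{eq:nonlin} along $c(t)=\Phi_t(x)$ with $|w|\le r$. The curve $z$ lies in $M$, since otherwise its distance to $M$ would grow exponentially in backward time. Put $h(x)=z(0)$.

By uniqueness, $h(x)$, $\psi(0)$ and $s(0)$ depend continuously and equivariantly on $x$, and $h(\Phi_tx)=z(t)$. The size of $w$ is $O(\|Y-X\|_{C^0})$. It remains to prove that $h$ is bijective.

Solve $\dot g=\psi g$ with $g(0)=e$. Replace $(c,z,\alpha)$ by $g\inv(c,z,\alpha)$, and use the time $\tau$ given by $d\tau=(1+s\beta)\,dt$, $\tau(0)=0$. By equivariance, the equation $\dot c=X(c)$ together with \eqref{eq:nonlin} becomes
\begin{equation}\label{eq:gauge}
\frac{dz}{d\tau}=Y(z),\qquad
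\frac{dc}{d\tau}=\frac{X(c)-\psi\cdot c}{1+s\beta(c)},\qquad
\frac{d\alpha}{d\tau}=\frac{-(z-c)-A_0(c)^*\alpha-\psi\cdot\alpha}{1+s\beta(c)},
\end{equation}
still with $(\psi,s)=-J(c)^*\alpha$. The transformation is reversible, and it preserves $|w|$ and the initial values.

Now regard the trajectory $z$ of $Y$ as given and $w=(z-c,\alpha)$ as the unknown. Then \eqref{eq:gauge} is the system \eqref{eq:lin} along $z$ plus a remainder, which equals $(Y(z)-X(z),0)$ at $w=0$. Since $X$, $J$ and $A_0$ are $C^1$, the remainder has small Lipschitz constant on $|w|\le r$, provided that $r$ was chosen small after $A_0$ was fixed. So for $Y$ close to $X$, each $z(0)\in M$ belongs to exactly one solution with $|w|\le r$. Transforming back, $c$ is a complete trajectory of $X$ near $M$, hence in $M$. Thus $z(0)$ has exactly one preimage under $h$.
\end{proof}

\section{Perturbations of invariant vector fields}\label{sec:pert}

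We need equivariant forms of the standard $C^1$ perturbation lemmas. They rest on the following extension property.

\begin{lemma}\label{lem:ext}
Let $\Sigma\subset M$ be a $C^1$ submanifold, $K\subset\Sigma$ a compact set and $O$ a neighborhood of $K$ in $M$, all $G$-invariant. Let $Z_0$ be an equivariant $C^1$ section of $TM|_\Sigma$, and $Q$ a continuous equivariant section of $\mathrm{End}(TM)|_\Sigma$ extending $\nabla Z_0$, both supported in $K$. Then there is $Z\in\fX$, supported in $O$, with $Z=Z_0$ and $\nabla Z=Q$ along $\Sigma$ and
\[
\|Z\|_{C^1}\le C_0\sup|Q|+C_1\sup|Z_0| .
\]
Here $C_0$ depends only on $M$, and $C_1$ only on $\Sigma,K,O$. If the data are smooth, so is $Z$.
\end{lemma}

\begin{proof}
Cover $K$ by finitely many charts in $O$ that flatten $\Sigma$ and distort lengths by a factor at most $2$. In each, extend the components of $Z_0$ in a smooth orthonormal frame to be constant in the normal directions. Patch by a partition of unity. The result obeys the bound, so we are reduced to $Z_0=0$. In that case Whitney's extension theorem gives a field with the required jet. Cut it off at distance $r$ from $\Sigma$. For small $r$ its $C^1$ norm is at most $C_0\sup|Q|$. Finally, average over $G$.
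\end{proof}

By a {\sf slice} at a point $x$ with stabilizer $H$ we mean a small $H$-invariant disc $V$ through $x$ complementary to $\ft_x$. Suppose $x$ is not a relative equilibrium, and let $\fg=\fh\oplus\fm$ be an invariant splitting. Then
\begin{equation}\label{eq:chart}
\fm\times\R\times V\to M,\qquad(\xi,t,v)\mapsto\exp(\xi)\cdot\Phi_t(v)
\end{equation}
is an $H$-equivariant chart at $x$. These charts define an $H$-equivariant {\sf holonomy} between slices at the two ends of an arc of trajectory. Its derivative is the linear flow on $\nu$. A point is {\sf noncritical} if it lies on no critical element.

\smallskip\noindent{\bf (P1)} (Franks' lemma \cite{Fr}.) {\em Given a neighborhood $\cU$ of $X$, there is $\varepsilon>0$ with the following property. Cut one period of a relative periodic orbit with stabilizer $H$ into arcs of duration between $\frac12$ and $3$. Compose the linear holonomy along each arc with an $H$-equivariant automorphism $\varepsilon$-close to the identity. Then the new maps are the linear holonomies of a field in $\cU$ that equals $X$ on the orbit.}

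This is Lemma~\ref{lem:ext} with $Z_0=0$. For $Q$, transport the logarithm of each automorphism along its arc and multiply by a bump function of integral one. For a single fixed orbit, no restriction on durations is needed.

\smallskip\noindent{\bf (P2)} {\em Let $x$ be a noncritical point of $Y$ with stabilizer $H$, and $x'$ a later point of its trajectory. Let $Y_k\to Y$, and let $x_k\to x$, $x_k'\to x'$ in $M^H$. Let $H$-isomorphisms $\nu_{x_k}\to\nu_{x_k'}$ converge to the linear holonomy. Then there are fields $Y_k'\to Y$ whose trajectory goes from $x_k$ to $x'_k$ with this linear holonomy. They equal $Y_k$ outside a given neighborhood of the $G$-orbit of a given interior subarc, and are smooth if the $Y_k$ are.}

Indeed, the $Y_k$-trajectories from $x_k$ and to $x_k'$ converge in $C^2$ to the same arc. Interpolate between them in $M^H$ along the subarc, remove the $C^1$-small defect by Lemma~\ref{lem:ext}, and correct the derivative as in (P1).

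\smallskip\noindent{\bf (P3)} {\em A field with a critical element can be approximated by smooth fields with a nearby critical element that has isomorphic linear part and near which the flow is linear. (That is, it acts by vector bundle automorphisms of a tubular neighborhood.) For a smooth field, the holonomy along a noncritical arc can be made linear near the base point by an arbitrarily small perturbation supported near the $G$-orbit of an interior subarc.}

First smooth the critical element and the field, and restore the orbit and its linear part by Lemma~\ref{lem:ext}. After that, each of the two changes consists in adding a field that vanishes to second order along the orbit or the arc. Such a field becomes $C^1$-small when it is cut off in a thin neighborhood.

\smallskip
The two remaining lemmas are deeper. Let $\Sigma$ be the set of points of one orbit type. Then $\Sigma/G$ is a Riemannian manifold, and $X$ induces a $C^1$ vector field on it.

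\smallskip\noindent{\bf (P4)} (Connecting lemma \cite{Ha,WX}.) {\em Let $q\in\Sigma/G$ be neither fixed nor periodic, and let $\cU$ be a neighborhood of $X$. There are $T,\rho>1$ such that the following holds for all small $\delta$. Let $\Delta$ be the tube swept out in time $T$ by the ball $B(q,\delta)$. Suppose $x,y\notin\Delta$, and the forward trajectory of $x$ and the backward trajectory of $y$ meet $B(q,\delta/\rho)$. Then $y$ is on the forward trajectory of $x$ for some $Y\in\cU$. The fields $X$ and $Y$ agree on $\Sigma/G$ outside $\Delta$, and on $M$ outside any given neighborhood of the closure of the preimage of $\Delta$.}

\smallskip\noindent{\bf (P5)} (Ergodic closing lemma \cite{M2,W,Ar1}.) {\em Let $\mu$ be an ergodic probability measure for the flow on $\Sigma/G$, not concentrated at a fixed point. There are $Y_k\to X$ in $\fX$ with periodic orbits in $\Sigma/G$ whose invariant probability measures converge weakly to $\mu$ on $M/G$.}

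\begin{remark}
These two lemmas are usually stated on compact manifolds, although \cite{Ar1} treats the second on noncompact ones. We use them in the local form in which they are proved. The length of the tube comes from a lemma on arbitrary sequences of linear isomorphisms of Euclidean spaces \cite{PR,WX}. The perturbation is a sum of bump functions in the tube, which may be taken as thin as one likes. Compactness serves only to bound the linear holonomy over unit time along the central trajectory. In $\Sigma/G$ this bound is inherited from $M$. Lift the perturbation horizontally to $\Sigma$ and extend it by Lemma~\ref{lem:ext}. Its $C^0$ norm tends to zero with the width of the tube, so the term involving $C_1$ is negligible and the extension is small in $\fX$.
\end{remark}

\section{Critical elements and their connections}\label{sec:conn}

This section is devoted to the following substitute for the Kupka--Smale theorem.

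\begin{proposition}\label{prop:KS}
Suppose $X$ satisfies (3) or (4) of Theorem~\ref{thm:main}. Then for every $Y$ near $X$, all critical elements are hyperbolic and all connections are transverse.
\end{proposition}

Let $\cU$ be an open neighborhood of $X$ whose members are all equivalent, strictly so in case (3). By Field's equivariant Kupka--Smale theorem \cite{F1}, $\cU$ contains a field $X_0$ with two properties. Its critical elements are hyperbolic. At each point $y$ of a connection, the intersections of the stable and unstable manifolds with $M^{G_y}$ are transverse in $M^{G_y}$.

\begin{lemma}
Every critical element of every $Y\in\cU$ is hyperbolic.
\end{lemma}

\begin{proof}
Hyperbolic critical elements are isolated, so $X_0$ has only countably many. The same is then true of every field in $\cU$. If a relative equilibrium is not hyperbolic, its linearization on a slice has an imaginary eigenvalue, possibly zero. Then (P3) produces uncountably many critical elements.

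Suppose a relative periodic orbit with stabilizer $H$ is not hyperbolic. Its linear return map $A$ normalizes the action of $H$. The vectors with bounded two-sided $A$-orbit form a nonzero $H$-invariant subspace $E$. On $E$, the map $A$ and the image $\bar H$ of $H$ generate a group with compact closure $C$, and $C/\bar H$ is abelian. Elements of finite order are dense in $C/\bar H$. The centralizer of $\bar H$ in $C$ maps onto an open subgroup of $C/\bar H$. Hence there is an $H$-equivariant $A'$ near the identity such that a power of $AA'$ acts on $E$ as an element of $H$. Now (P1) and (P3) again produce uncountably many critical elements.
\end{proof}

Suppose some $Y\in\cU$ has a non-transverse connection from $\gamma$ to $\gamma'$, with stabilizer $H$ and spaces $V^u,V^s\subset V$. We put it in a normal form. Approximate $Y$ by a smooth field that is linear near $\gamma$ and $\gamma'$. Restore the connection by (P2), with the triple $(V,V^u,V^s)$ unchanged up to $H$-isomorphism. This is possible because nearby $H$-invariant subspaces of equal dimension differ by an $H$-equivariant map near the identity.

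Choose points $x_-$ and $x_+$ of a connecting trajectory, deep inside the two linear neighborhoods. Choose affine slices at these points inside the fibers of the tubular neighborhoods. We take the first to contain the direction $\nu^s(\gamma)$, and the second the direction $\nu^u(\gamma')$. By (P3) we may assume that the holonomy between them is linear near $x_-$, and we use it to identify both with a ball in $V$. The stable coordinate at $\gamma$ and the unstable coordinate at $\gamma'$ are then linear maps $a$ and $b$ on $V$, with
\[
\ker a=V^u,\qquad\ker b=V^s .
\]
We call the resulting field in $\cU$ a {\sf linear model} of the connection. Put $I=V^u\cap V^s$ and $C=V/(V^u+V^s)\ne0$.

\begin{lemma}\label{lem:forced}
Every non-transverse connection of a field in $\cU$ is forced. In case (4), no such connection begins or ends at a relative equilibrium.
\end{lemma}

\begin{proof}
Let $y$ be a point of a connection. Let $W^u,W^s$ be small neighborhoods of $y$ in the unstable and stable manifolds, taken in their manifold topologies. For a closed subgroup $K\subset G_y$ put
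\[
e_K(y)=\dim(W^u\cap W^s\cap M^K)-\dim(W^u\cap M^K)-\dim(W^s\cap M^K)+\dim M^K,
\]
where $\dim$ is the local topological dimension at $y$. An equivalence preserves $M^K$ and restricts to homeomorphisms of the stable and unstable manifolds in their manifold topologies. So it preserves $e_K$. For $X_0$ we have $e_{G_y}(y)=0$ for all $y$, and hence this holds throughout $\cU$.

In a linear model, the chart \eqref{eq:chart} shows that $e_K(y)=\dim C^K$ for small $y\in I$. Thus $C^{H_y}=0$ for all $y\in I$. Taking $y=0$ gives $C^H=0$. Taking $y\ne0$ in an irreducible summand of $I$ shows that this summand does not occur in $C$. Since $V\oplus I\cong V^u\oplus V^s\oplus C$, the connection is forced.

In case (4) it follows that the connections of $X$ with an end at a relative equilibrium are transverse. So $e_{\{1\}}$ vanishes on them, and on the connections of this kind of every field in $\cU$. But in a linear model $e_{\{1\}}=\dim C>0$.
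\end{proof}

\begin{lemma}\label{lem:mod}
No field in $\cU$ has a non-transverse connection between relative periodic orbits. In case (3), no field in $\cU$ has a non-transverse connection of any kind.
\end{lemma}

\begin{proof}
Let $Y$ be a linear model of such a connection, and in this proof let $\Phi$ be its flow.

\smallskip\noindent{\em A deformation.}
Up to the action of $G$, the flow on a fiber of $\nu^s(\gamma)$ is given by a linear one-parameter group or by a return map $A$ of time $T$. Discard the elliptic factor in its real Jordan decomposition. What remains is $e^{t\Lambda}$, respectively $e^{T\Lambda}$, where $\Lambda$ has negative real eigenvalues. The map $\Lambda$ commutes with the stabilizer. In the periodic case this is because conjugation by $A$ has bounded powers on the linear span of the stabilizer, so only the elliptic factor acts there. Hence $\Lambda$ extends to a $G\times\R$-invariant endomorphism of $\nu^s(\gamma)$, and $|\Phi_tw|$ is uniformly comparable to $|e^{t\Lambda}w|$.

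For small $\sigma$ add to $Y$ the vertical field $\sigma\Lambda$ near $\gamma$, with a fixed cutoff. This speeds up the contraction at $\gamma$ by the factor $1+\sigma$. It does not change the expansion at $\gamma'$, even if $\gamma'=\gamma$. Using (P2) and (P3), restore the connection from $x_-$ to $x_+$ and its linear holonomy. We obtain linear models $Y_\sigma\in\cU$ with the same $V,a,b$. For $v\in V$ define
\[
t^-(v)=\sup\{t:|e^{-t\Lambda}a(v)|\le1\},\qquad t^+(v)=\sup\{t:|\Phi_t\,b(v)|\le1\}.
\]
When large, $t^-(v)$ lies between two positive multiples of $-\log|a(v)|$, and $t^+(v)$ between two positive multiples of $-\log|b(v)|$. Up to bounded errors, the $Y_\sigma$-trajectory of a small $v$ has just spent time $t^-(v)/(1+\sigma)$ near $\gamma$, and is about to spend time $t^+(v)$ near $\gamma'$.

\smallskip\noindent{\em A threshold.}
For uncountably many $\sigma$, the holonomy is linear on a ball of one fixed small radius $3r$. Choose a complement $U$ of $I$ in $V^u$, and let $S$ be the sphere of radius $r$ in $U$. Put
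\[
Z(t,s)=\{v\in V:\ t^-(v)\ge t,\ t^+(v)\le s\}.
\]
For large $s$ this set contains $S$. Call $(t,s)$ {\sf unlinked} if $S$ is contractible in $Z(t,s)$. If $U=0$, this is to mean that $Z(t,s)$ is nonempty. The property persists when $t$ decreases or $s$ increases. Let $\kappa$ be the infimum of the numbers $k>0$ such that $(t,kt)$ is unlinked for all large $t$. We claim that $0<\kappa<\infty$.

Choose $v_0\notin V^u+V^s$. Then $b$ is injective on $U\oplus\R v_0$. On the cone over $S$ with vertex $\varepsilon v_0$ we have $|a|\le c_1\varepsilon$ and $|b|\ge c_2\varepsilon$. Taking $\varepsilon=e^{-c_3t}$ with $c_3$ large shows that $\kappa<\infty$.

Next write $V=U\oplus V^s\oplus C'$. If the $U$-component of $v$ vanishes, then $|b(v)|\le c_4|a(v)|$, because the projection $V\to C$ factors through $a$. So for small $k$ and large $t$, the projection to $U$ maps $Z(t,kt)$ into $U\setminus0$. It is the identity on $S$. Hence $\kappa>0$.

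For large $t$ and $s$, a contraction of $S$ in $Z(t,s)$ can be moved into the ball of radius $2r$. To see this write $V=I\oplus U\oplus U'$. On $Z(t,s)$ the $U'$-component is small. Delete the $I$-component, and retract the $U$-component radially to the ball of radius $r$. This leaves $a$ unchanged. It either leaves $b$ unchanged or keeps $|b|$ bounded below. So it maps $Z(t,s)$ into itself, and it fixes $S$.

\smallskip\noindent{\em The contradiction.}
Choose equivalences $h_\sigma$ from $X$ to $Y_\sigma$. The triples $(\sigma,Y_\sigma,h_\sigma)$ form an uncountable subset of a separable metric space, so one of them is a limit of others. We can thus find $\sigma<\sigma'$ and an equivalence $h$ from $Y_\sigma$ to $Y_{\sigma'}$, with $h$ as close to the identity as we wish and both fields as close as we wish to one fixed model.

For $|v|\le2r$ let $\bar h(v)$ be the $V$-coordinate of $h(v)$ in the chart \eqref{eq:chart} of $Y_{\sigma'}$. The map $\bar h$ is continuous and close to the identity. Since $h$ is close to the identity, it matches the stay near $\gamma$, the passage along the connection and the stay near $\gamma'$ of $v$ with those of $\bar h(v)$.

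The duration of each stay changes by a bounded amount. Near a relative periodic orbit, this is because the bundle projection maps both flows to the same unit speed flow on a circle in $M/G$, and $h$ is close to the identity. Near a relative equilibrium it is because $h$ is strict, and a stay spends only a bounded time outside any fixed smaller neighborhood. Therefore, with $\theta=(1+\sigma')/(1+\sigma)>1$,
\[
t^-(\bar h(v))=\theta\,t^-(v)+O(1),\qquad t^+(\bar h(v))=t^+(v)+O(1),
\]
and infinite values correspond. In particular $\bar h(S)\subset V^u$, and $\bar h|_S$ is linearly homotopic to the inclusion within $V^u$, away from $I$. Applying $\bar h$ to a contraction shows that if $(t,s)$ is large and unlinked, then so is $(\theta t-c,s+c)$, for a constant $c$. Hence $\kappa\le\kappa/\theta$, which is absurd.
\end{proof}

The three lemmas prove Proposition~\ref{prop:KS}.

\section{Induction on orbit types}\label{sec:ind}

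We now pass from critical elements to all of $M$. Assume (3) or (4), and let $\cU$ be as in Section~\ref{sec:conn}. Every field in $\cU$ has finitely many relative equilibria and countably many critical elements. It has only finitely many relative periodic orbits of period below any bound, since otherwise they would converge to a critical element.

Order the finitely many orbit types so that larger stabilizers come first. Let $\Sigma$ be the set of points of type $(H)$, and $M'$ the union of the sets of earlier type. The set $M'$ is compact, possibly empty. {\em We assume that $M'$ is regular and prove that $\Sigma$ is regular.} Let $B_0$ be the union of $M'$ and the relative equilibria. It is compact, invariant and regular.

Let $N$ be the normalizer of $H$, let $F=M^H$, and let $F^\circ=F\cap\Sigma$. Then $F^\circ$ is open in $F$, its complement lies in $M'$, and $F^\circ/N=\Sigma/G$. Section~\ref{sec:reg} applies to the $N$-manifold $F$, and we say ``in $F$'' when we use its notions there. For $x\in F$ the normal space in $F$ is $\nu_x^H$. So a regular subset of $M$ meets $F$ in a set that is regular in $F$. In particular, critical elements in $F$ are hyperbolic and connections in $F$ are transverse.

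By a {\sf periodic orbit} we now mean a relative periodic orbit of the $N$-manifold $F^\circ$. Let $P\subset F$ be the closure of the union of the periodic orbits. For a critical element $\gamma$ in $F$, let $\cW^u(\gamma)$ and $\cW^s(\gamma)$ be the closures of $W^u(\gamma)\cap F^\circ$ and $W^s(\gamma)\cap F^\circ$. Write $x\rightsquigarrow y$ if there are $x_k\in F^\circ$ and $t_k\ge0$ such that $x_k\to x$ and $\Phi_{t_k}x_k$ converges to a point of $N\cdot y$.

\begin{lemma}\label{lem:gen}
Let $\gamma,\gamma'$ be critical elements in $F$, and let $q\in F^\circ$ be noncritical.
\begin{enumerate}
\item[(a)] If $q\in\cW^u(\gamma)$ and $q\rightsquigarrow y\in F^\circ$, then $y\in\cW^u(\gamma)$. The same holds for $\cW^s$ with time reversed.
\item[(b)] If $q\in\cW^u(\gamma)\cap\cW^s(\gamma')$, then connections from $\gamma$ to $\gamma'$ pass arbitrarily close to $q$.
\item[(c)] Every nonempty compact invariant subset of $F^\circ$ meets $P$ or contains a relative equilibrium.
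\item[(d)] If $P$ contains no relative equilibrium, then every ergodic measure on $P/N$ carried by $F^\circ/N$ is a weak limit of measures on periodic orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
The four assertions are preserved by equivalences. For (d), recall that an equivalence of flows without fixed points on a compact space is a conjugacy up to a continuous time change. It therefore induces a homeomorphism between the spaces of invariant probability measures, which preserves invariant null sets. So it suffices to prove the assertions for one field in $\cU$.

Consider the following conditions on $Y\in\cU$, where $\gamma_Y,\gamma'_Y$ are local continuations of critical elements:
\begin{itemize}
\item $W^u(\gamma_Y)$, or $W^s(\gamma_Y)$, meets a given open subset of $F^\circ$;
\item $W^u(\gamma_Y)\cap W^s(\gamma'_Y)$ meets a given open subset of $F^\circ$;
\item some periodic orbit has its measure in a given open set of measures on $F/N$.
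\end{itemize}
Each is open, by hyperbolicity and transversality. Countably many local continuations account for all critical elements of all fields in $\cU$, and the open sets may be taken from countable bases. By Baire's theorem some $Y\in\cU$ lies on the boundary of none of these conditions. Any one of them that holds for arbitrarily small perturbations of $Y$ then holds for $Y$.

For this field, (c) and (d) follow from (P5). For (a), suppose $y\notin\cW^u(\gamma)$. Then $y$ is away from a thin tube at $q$. Apply (P4) at $q$ to a point of $W^u_{\rm loc}(\gamma)\cap F^\circ$ and to a point $\Phi_{t_k}x_k$ near $N\cdot y$. After perturbation $W^u(\gamma)$ meets any given neighborhood of $y$, a contradiction. For (b), apply (P4) to points of $W^u_{\rm loc}(\gamma)\cap F^\circ$ and $W^s_{\rm loc}(\gamma')\cap F^\circ$. The new connection enters the tube, so it passes close to $q$.
\end{proof}

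Call $K\subset F$ a {\sf limit set} if it is a Hausdorff limit of periodic orbits, or has the form $N\cdot\omega(x)$ or $N\cdot\alpha(x)$ with $x\in F^\circ$. Then $K/N$ is connected, and $z\rightsquigarrow y$ for all $z,y\in K$.

A limit set may run through $M'$, where the connecting lemma for $\Sigma$ is not available. The next lemma uses shadowing to get across that part.

\begin{lemma}\label{lem:key}
Let $B\supset F\setminus F^\circ$ be compact, invariant and regular in $F$. Let $K$ be a limit set not contained in $B$, and let $z\in K\cap B$. Let $\gamma$ be a critical element in $F$ that lies near $B$ and passes close to $z$. Then $K\setminus B$ contains a noncritical point, and
\[
K\setminus B\subset\cW^u(\gamma)\cap\cW^s(\gamma).
\]
\end{lemma}

\begin{proof}
If $K\setminus B$ consisted of critical elements, the continuum $K/N$ would have a nontrivial partition into countably many closed sets. This is impossible by Sierpi\'nski's theorem.

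Let $y\in K\setminus B$, and take $x_k\to z$ and $t_k$ as in the definition of $z\rightsquigarrow y$. Choose a small $r<\mathrm{dist}(y,B)$ that is not the maximum of $\mathrm{dist}(\cdot,B)$ on any critical element. Let $s_k<t_k$ be the first time at which the trajectory of $x_k$ is at distance $r$ from $B$. Then $s_k\to\infty$, and we may assume $\Phi_{s_k}x_k\to q\in F^\circ$. The point $q$ is at distance $r$ from $B$, and its backward trajectory stays within distance $r$. So $q$ is noncritical. Also $q\rightsquigarrow y$.

Splice a backward trajectory in $\gamma$ with the arc $\Phi_{[0,s_k]}x_k$. The resulting curve lies in $W^u(\gamma)$ and ends within $O(e^{-\lambda s_k})$ of $\Phi_{s_k}x_k$. As $F^\circ$ is open, $q\in\cW^u(\gamma)$. Lemma~\ref{lem:gen}(a) gives $y\in\cW^u(\gamma)$. Reversing time gives $y\in\cW^s(\gamma)$.
\end{proof}

\begin{remark}\label{rem:cycle}
A noncritical point of $F^\circ$ on a cycle of connections in $F$ belongs to $P$. Indeed, the cycle is compact, regular in $F$ and chain recurrent, so Lemma~\ref{lem:rec} applies. (A chain from $x$ to $g\cdot x$ can be repeated until a power of $g$ is near the identity.)
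\end{remark}

\begin{lemma}\label{lem:dim}
On $P$ the function $d$, computed in $M$, is constant and equal to $d_0=\dim G/H+1$.
\end{lemma}

\begin{proof}
We have $d\le d_0$ on $F$. If the lemma fails, some Hausdorff limit $K$ of periodic orbits $O_k$ contains a point with $d<d_0$. It then contains a recurrent point $z$ with $d(z)<d_0$. This point lies in $B_0$.

If $K\subset B_0$, Lemma~\ref{lem:rec} gives $d(z)=d(O_k)=d_0$ for large $k$, a contradiction. Otherwise, use Lemma~\ref{lem:rec} to choose a critical element $\gamma$ in $F$, near $B_0$ and passing close to $z$, on which $d=d(z)$. By Lemmas~\ref{lem:key} and \ref{lem:gen}(b), a connection from $\gamma$ to itself contains a noncritical point of $F^\circ$. At this point $d=d_0$. That contradicts Lemma~\ref{lem:count}, applied in $M$.
\end{proof}

Thus $P$ contains no relative equilibrium, and $(N/H)\times\R$ acts locally freely near $P$. Let $P_i$ be the union of the Hausdorff limits of sequences of distinct periodic orbits of index $i$ in $F$. It is compact, and $P$ is the union of the sets $P_i$ and the periodic orbits.

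We use the following lemma of Ma\~n\'e \cite[Lemma II.3]{M2}. Consider a family of periodic sequences of linear isomorphisms of a Euclidean space, bounded together with their inverses, all of whose $\varepsilon$-perturbations are hyperbolic. Then there are $m,C,\eta>0$ with the following properties. For a block of $m$ consecutive maps, let $\varphi^s$ be the logarithm of its norm on the stable space, and $\varphi^u$ the logarithm of its conorm on the unstable space. In a sequence of period $n\ge m$, every block has $\varphi^u-\varphi^s\ge\eta$. Over the first $l=\lfloor n/m\rfloor$ consecutive blocks, $\sum\varphi^s\le C-\eta l$ and $\sum\varphi^u\ge\eta l-C$. Statements about a zero space are to be omitted.

By (P1) and Proposition~\ref{prop:KS}, this applies to $\nu^H$ over the periodic orbits. We start at any point and use steps of duration $1$, except for a last step of duration less than $2$. Regard $\varphi^s(x),\varphi^u(x)$ as defined by the time $m$ map at $x$, and decrease $\eta$. For every point $x$ of a periodic orbit of sufficiently large period $T$ we get, with $l=\lfloor T/m\rfloor$,
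\begin{equation}\label{eq:mane}
\varphi^u(x)-\varphi^s(x)\ge\eta,\qquad
\sum_{j<l}\varphi^s(\Phi_{jm}x)\le-\eta l,\qquad
\sum_{j<l}\varphi^u(\Phi_{jm}x)\ge\eta l .
\end{equation}
The splittings over the long orbits of index $i$ are therefore uniformly dominated. They extend to a continuous dominated splitting $\nu^H=E^1\oplus E^2$ over the closure of the union of these orbits, which contains $P_i$. The functions $\varphi^s,\varphi^u$ extend as well.

\begin{lemma}\label{lem:pliss}
Let $K$ be a Hausdorff limit of distinct periodic orbits $O_k$ of index $i$. Then infinitely many $O_k$ are related in $F$ to one periodic orbit $O$ of index $i$. Consequently $K\subset\cW^u(O)\cap\cW^s(O)$.
\end{lemma}

\begin{proof}
On a long orbit, \eqref{eq:mane} lets us choose numbers $c_j$, $j\in\Z/l$, with sum zero and
\[
\varphi^s(\Phi_{jm}x)+\eta/2\le c_j\le\varphi^u(\Phi_{jm}x)-\eta/2,\qquad 0\le j<l .
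\]
Let $p$ be the point $\Phi_{jm}x$ at which $c_0+\dots+c_{j-1}$ is largest. Starting from $p$, the forward sums of the $c_j$ are nonpositive and the backward sums are nonnegative. So the forward products of the norms on $E^1$, and the backward products of the norms of the inverses on $E^2$, decay at a uniform exponential rate. The leftover arc of duration $T-lm$ contributes one bounded factor per period, which is absorbed when $l$ is large.

The action is locally free near $P$, so the holonomies between slices in $F$ are uniformly $C^1$. By domination they have locally invariant plaques tangent to $E^1$ and $E^2$, which are uniformly $C^1$ \cite[Theorem 5.5]{HPS}. By the estimate on products, discs of uniform size in the two plaques at $p$ lie in the stable and the unstable manifold of the orbit.

Pass to a subsequence along which the points $p_k\in O_k$ converge. For large $k,k'$, the local $N\times\R$ saturation of the unstable disc at $p_k$ crosses the stable disc at $p_{k'}$. So these orbits are pairwise related; let $O$ be one of them. The closed invariant sets $\cW^u(O)$ and $\cW^s(O)$ contain all of them, and hence contain $K$.
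\end{proof}

\begin{lemma}\label{lem:tang}
The set $P$ is regular in $F$.
\end{lemma}

\begin{proof}
We show that each $P_i$ is hyperbolic in $F$. By the usual compactness argument, it is enough that every ergodic measure $\mu$ on $P_i/N$ have negative Lyapunov exponents on $E^1$ and positive ones on $E^2$.

Suppose first that $\mu$ is carried by $B/N$, where $B$ is the union of $B_0\cap F$ and at most one periodic orbit. Let $z\in P_i\cap B$ be recurrent. Choose $K=\lim O_k$ containing $z$, and $O$ as in Lemma~\ref{lem:pliss}. By Lemma~\ref{lem:rec}, the orbit closure of $z$ is hyperbolic in $F$. We claim that its index is $i$.

If $K\subset B$, the claim follows from Lemma~\ref{lem:rec} applied to the $O_k$. Otherwise take a critical element $\gamma$ near $B$ that passes close to $z$ and has the index of $z$. Lemmas~\ref{lem:key} and \ref{lem:pliss} give a noncritical point of $F^\circ$ in
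\[
\cW^u(\gamma)\cap\cW^s(\gamma)\cap\cW^u(O)\cap\cW^s(O).
\]
By Lemma~\ref{lem:gen}(b), $\gamma$ and $O$ are related, and the claim follows. A dominated splitting with given ranks is unique, so $E^1\oplus E^2$ is the hyperbolic splitting at $z$. By Poincar\'e recurrence this holds almost everywhere.

In the remaining case $\mu$ is carried by the noncritical part of $F^\circ/N$. By Lemma~\ref{lem:gen}(d) it is a limit of measures on distinct periodic orbits $O_k'$. We may assume that they have a common index $j$ and a Hausdorff limit $K'$. Take a noncritical point $z\in F^\circ$ over the support of $\mu$. It lies in $K'$, and also in a limit $K$ of orbits of index $i$. By Lemmas~\ref{lem:pliss} and \ref{lem:gen}(b), an orbit of index $i$ is related to one of index $j$. So $i=j$. Integrating \eqref{eq:mane} over $O'_k$ and passing to the limit gives $\int\varphi^s\,d\mu\le-\eta$ and $\int\varphi^u\,d\mu\ge\eta$, as required.
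\end{proof}

Next we treat the directions normal to $F$, in which perturbations must commute with $H$.

\begin{lemma}\label{lem:norm}
The set $P$ is regular in $M$.
\end{lemma}

\begin{proof}
Only the noncritical points $x\in P\cap F^\circ$ are in question. The flow on $P$ is chain recurrent, so the connected component $P_x$ of $x$ in $P$ is chain transitive. By Lemma~\ref{lem:pliss} and Remark~\ref{rem:cycle}, the component of $N\cdot x$ in $P/N$ contains a periodic orbit. Hence $P_x$ meets a periodic orbit $O$.

By Lemma~\ref{lem:dim}, $\nu$ is an $H$-vector bundle over $P_x$. It suffices to show that for each irreducible real representation $\varrho$ of $H$, the linear flow on $\mathrm{Hom}_H(\varrho,\nu)$ over $P_x$ is hyperbolic. By Schur's lemma, a nonzero element of this bundle is a multiple of an isometric embedding.

Selgrade's theorem \cite{Se} says that a linear flow over a compact chain transitive base is a direct sum of invariant subbundles with chain transitive projectivizations. If our flow is not hyperbolic, one such summand $\cE$ is neither uniformly contracted nor uniformly expanded. Since $\mathbb P\cE$ is connected, for every $T>0$ some nonzero vector of $\cE$ has the same length at times $0$ and $T$.

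Fix $\varepsilon>0$. By compactness there is $\ell$ such that any two points of $\mathbb P\cE$ are joined by an $\varepsilon$-chain of duration at most $\ell$ that passes over $x$. (Jumps of a chain are at least one unit of time apart.) Take $T\gg\ell/\varepsilon$. Form a closed chain from $k$ copies of an arc of duration $T$ with zero growth and one arc over $O$ of duration $4(T+2\ell)$, joining consecutive arcs by such chains. For large $k$, the total logarithmic growth along the chain is at most $\varepsilon$ times its duration in absolute value.

By Lemma~\ref{lem:tang} we can shadow the projection of this chain by a periodic curve $z$ in $F$. For small $\varepsilon$ it passes near $x$, so it lies on a periodic orbit $O'$. It goes around $O'/N$ exactly once. Indeed, consider its excursions outside a fixed small neighborhood of $N\cdot x$. Measured in the time of the flow, one of them lasts at least $2(T+2\ell)$, and all the others last at most $\frac32(T+2\ell)$.

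Cut the chain into arcs of duration between $1$ and $2$, at times $t_j$ that include the jumps. At time $t_j$ the chain specifies a subspace of $\nu$ isomorphic to $\varrho$. Move it to a nearby $H$-invariant subspace $L_j\subset\nu_{z(t_j)}$. The linear holonomy along $z$ maps $L_j$ conformally onto an $H$-invariant subspace close to $L_{j+1}$, with nearly the same factor as along the chain. Compose these holonomies with $H$-equivariant isometries and with a common scalar, so that $L_j$ goes to $L_{j+1}$ and the product of the factors is $1$. All these corrections tend uniformly to the identity as $\varepsilon\to0$.

By (P1) they are realized by a field in $\cU$. Its return map along $O'$ is an isometry on $L_0$. This contradicts Proposition~\ref{prop:KS}.
\end{proof}

The set $B_1=B_0\cup G\cdot P$ is therefore regular. It contains every critical element in $F$.

\begin{lemma}\label{lem:limit}
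For $x\in F^\circ$ the sets $\alpha(x)$ and $\omega(x)$ lie in $B_1$.
\end{lemma}

\begin{proof}
Let $K$ be $N\cdot\alpha(x)$ or $N\cdot\omega(x)$. By Lemma~\ref{lem:gen}(c), $K\cap B_1$ is nonempty, so it contains a recurrent point. Choose a critical element $\gamma$ in $F$ passing close to this point, as in Lemma~\ref{lem:rec}. A point $y\in K\setminus B_1$ would be noncritical, and would lie in $\cW^u(\gamma)\cap\cW^s(\gamma)$ by Lemma~\ref{lem:key}. Lemma~\ref{lem:gen}(b) and Remark~\ref{rem:cycle} would then give $y\in P$, which is absurd.
\end{proof}

\begin{lemma}\label{lem:last}
Every point $x\in F^\circ\setminus B_1$ is regular in $M$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:shad} to $B_1$, with $\cV$ so small that its closure misses $G\cdot\Phi_{[-1,1]}x$. By Lemma~\ref{lem:limit}, the trajectory of $x$ stays near $B_1$ for $|t|\ge t_0$. Put $x^\pm=\Phi_{\pm t_0}x$.

Choose a recurrent point $z\in\omega(x)$ and times $t_k\to\infty$ with $\Phi_{t_k}x\to z$. By Lemma~\ref{lem:rec} there is a critical element $\gamma'$ of $M$, near $B_1$ and of index $u(z)$, that contains a point of $F$ close to $z$. Splice $\Phi_{[t_0,t_k]}x$ with the forward trajectory of this point. We obtain points $x_k^+\in W^s(\gamma')\cap F$ that converge to $x^+$ and whose forward trajectories stay in $\cV$.

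The spaces $D^+_{x_k^+}$ have dimension $u(z)$. By Lemma~\ref{lem:shad}(b) their limits lie in $D^+_{x^+}$. The same estimate, applied to $\Phi_{t_k}x\to z$, gives $\dim D^+_{x^+}\le\dim D^+_z=u(z)$. Hence $D^+_{x^+_k}\to D^+_{x^+}$. Reversing time, we find a critical element $\gamma$ and points $x_k^-\in W^u(\gamma)\cap F$ converging to $x^-$, with $D^-_{x_k^-}\to D^-_{x^-}$.

Join $x_k^-$ to $x_k^+$ by (P2), perturbing only outside $\cV$. All the subspaces involved are $H$-invariant. We can therefore prescribe the linear holonomy so that $D^-_{x_k^-}$ and $D^+_{x_k^+}$ are in the same relative position as $D^-_x$ and $D^+_x$. For large $k$ the new field lies in $\cU$, so the new connection from $\gamma$ to $\gamma'$ is transverse. Thus $D_x^-\cap D_x^+=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Conditions (1) and (2) are equivalent by Corollary~\ref{cor:12}. They imply (3) by Theorem~\ref{thm:stab}. They also imply (4), since a forced connection is not regular. Under (3) or (4), Lemmas~\ref{lem:norm} and \ref{lem:last} show that $\Sigma=G\cdot F^\circ$ is regular whenever $M'$ is. By induction $M$ is regular.
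\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:flow} and \ref{cor:diff}]
Without relative equilibria, (4) is just structural stability. For finite $G$, condition (2) is the same as for the trivial group. This proves Corollary~\ref{cor:flow}.

The suspension of $f$ has no relative equilibria, and a nearby invariant field has an equivariant return map $f'$ close to $f$. If $f$ is stable, then
\[
(x,t)\mapsto\big(\exp(t\psi(hx))\cdot hx,\ t\big),\qquad0\le t\le1,
\]
is an equivalence between the suspensions of $f$ and $f'$. So the suspension of $f$ is structurally stable, and Corollary~\ref{cor:flow} applies. Conversely, restrict the homeomorphism of Theorem~\ref{thm:stab} to the cross section, and slide it back to the section along the perturbed flow. This conjugates $f$ to $f'$ up to a continuous equivariant map $M\to G$ with values near the identity. Its logarithm is the required $\psi$.
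\end{proof}

\section{Relation with the work of Field, Lerman, Ma\~n\'e and Hayashi}\label{sec:rel}

Stability modulo drift goes back to Field. He proved a stability theorem for equivariant diffeomorphisms under hyperbolicity and transversality hypotheses \cite{F2}, and one for diffeomorphisms and flows that are Anosov transverse to an action with orbits of constant dimension \cite{F3}. Dos Reis \cite{dR} treated invariant vector fields on surfaces. Theorem~\ref{thm:stab} continues that line of results. We know of no earlier necessity theorem for general actions in arbitrary dimension.

Lerman \cite{L} proposed that genericity should be a property of isomorphism classes of invariant vector fields. Condition (2) fits this point of view. By Lemma~\ref{lem:dich}, it implies that every continuous invariant vector field has the form $L_XZ+fX+\psi_M$, with $Z$, $f$ and $\psi$ continuous and equivariant. To first order, then, every perturbation is isomorphic to a change of coordinates and time. Regularity also makes sense where the dimension of the orbits jumps, which is why it can serve as the inductive hypothesis.

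For diffeomorphisms without symmetry, the equivalence of (1) and (2) is due to Ma\~n\'e \cite{M1}. Coupling a linear system with its adjoint to make it hyperbolic is a device of Mitropolsky, Samoilenko and Kulik \cite{MSK}, and \eqref{eq:lin} is also the Hamiltonian system of a linear-quadratic control problem. Our use of it is the change of gauge \eqref{eq:gauge}, which shows that $h$ is bijective. Moduli of saddle connections were discovered by Palis \cite{P} and developed in \cite{NPT}. The threshold $\kappa$ of Lemma~\ref{lem:mod} is a variant that needs no assumption on the spectrum or on the dimension of the intersection.

Lemma~\ref{lem:gen} adapts known generic consequences of the connecting and closing lemmas \cite{Ar2,CMP,ABC}. Lemmas~\ref{lem:pliss} and \ref{lem:tang} follow the method of Pliss, Liao and Ma\~n\'e. Lemma~\ref{lem:dim} extends Hayashi's separation of zeros from periodic orbits to all orbits of lower dimension. Lemma~\ref{lem:key} is what allows these arguments to cross from one orbit type to another.

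Theorem~\ref{thm:main} shows that forced connections at relative equilibria are the only way in which symmetry can make the stability conjecture fail. It does not decide which fields with such connections are structurally stable in the non-strict sense. The singular horseshoes of Labarca and Pacifico \cite{LP}, which are stable on a manifold with boundary, suggest that this class contains non-hyperbolic chaotic flows.

\end{document}
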